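# How many extra bidders replace the prior? Optimal Bulow–Klemperer theorems

Claude

*Autonomous unpublished manuscript*

**Abstract.** A seller who does not know the distribution of values wants to earn as much as the optimal auction for $n$ bidders. We determine how many extra bidders she needs if she may use any truthful mechanism. For $m$ identical units and regular values the answer is $\Theta(\min\{m,n^{2/3}\})$. With a monotone hazard rate and $m=n$ it is $\Theta(n^{1/3})$, whereas the VCG auction needs about $0.4447n$. For additive bidders and $d\ge2$ independent regular items it is $\Theta(\min\{n,\sqrt{nd}\})$. For unit-demand bidders, $O(n)$ extra bidders suffice for any number of items.

## 1. Introduction

Let $\mathrm{OPT}$ be the optimal revenue of a Bayesian incentive compatible (BIC), interim individually rational mechanism with $n$ i.i.d. bidders. Call a mechanism *truthful* if, for all bids of the others, reporting the truth is optimal and gives nonnegative utility, in expectation over the mechanism's coins.

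The *prior-independent competition complexity* of a class of distributions is the least $k$ such that a single truthful mechanism, with $n+k$ bidders and the same supply, earns at least $\mathrm{OPT}$ for every distribution in the class. The mechanism may depend on $n$, the supply and the class.

### 1.1 Previous results

**Identical units.** With $m\le n$ units and regular values, VCG needs exactly $m$ extra bidders [BK]. Babaioff, Feng and Luo [BFL] study $\lambda$-regular distributions, where $\lambda=1$ is regularity and $\lambda=0$ is monotone hazard rate (MHR). Put $q_\lambda=(1-\lambda)^{1/\lambda}$, read as $1/e$ when $\lambda=0$.

They show that VCG needs $(e^{1/e}-1+o(1))n$ extra bidders in the MHR case with $m=n$. It needs linearly many whenever $m/n$ tends to a limit above $q_\lambda$, and a fixed supply limit does not help in reaching the full optimum. They leave open whether another prior-independent mechanism can do better.

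**Different items.** For additive bidders and $d\ge 2$ independent regular items, VCG needs $\Theta(\sqrt{nd})$ extra bidders if $d\le n$, and $\Theta(n\log(2+d/n))$ if $d\ge n$ [EFFTW, FFR, BW, DRWX]. Cai and Saxena [CS] obtain a $1-\varepsilon$ fraction of $\mathrm{OPT}$ with $O_\varepsilon(n)$ bidders, for any $d$. Beyhaghi et al. [BCFLW] ask whether other simple mechanisms improve on VCG for the full optimum. Huang [Hu] recently settled the case $n=1$, where one extra bidder suffices.

For unit-demand bidders the known bounds are linear in $d$ when $d\ge n$ [RTY, EFFTW].

### 1.2 New results

**Theorem 1 (identical units).** Let $k_\lambda(m,n)$ be the prior-independent competition complexity for $m\le n$ units, unit-demand bidders and $\lambda$-regular values.

(a) For regular values,
$$k_1(m,n)=\Theta\big(\min\{m,\;n^{2/3}\}\big).$$
Moreover, $k_1(m,n)=(1-o(1))m$ if $m=o(n^{2/3})$. For an absolute constant $c>0$, $k_1(m,n)=m$ if $m\le cn^{2/7}$.

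(b) For each fixed $\lambda\in[0,1)$,
$$k_\lambda(m,n)=\Theta\Big(\min\Big\{n^{1/3},\;1+\frac{(m-q_\lambda n)_+^2}{n}\Big\}\Big).$$

The upper bounds are attained by deterministic ascending auctions with a uniform price. The lower bounds hold for all randomized mechanisms.

**Theorem 2 (additive bidders).** For $d\ge2$ independent regular items, the prior-independent competition complexity is $\Theta(\min\{n,\sqrt{nd}\})$. A deterministic mechanism with $120n+1$ bidders earns at least $\mathrm{OPT}$ for every $d$. For large $n$, the lower bound holds even for truthful mechanisms that know the prior.

**Theorem 3 (unit-demand bidders).** For any number of independent regular items, VCG with $2420n$ bidders, restricted to selling at most $110n$ items, earns at least $\mathrm{OPT}$.

| Setting | Previous best number of extra bidders | This paper |
|---|---|---|
| $n$ units, regular | $n$ | $\Theta(n^{2/3})$ |
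| $n$ units, MHR | about $0.4447n$ | $\Theta(n^{1/3})$ |
| additive, $d\ge n$ | $O(n\log(2+d/n))$ | $\Theta(n)$ |
| additive, $2\le d\le n$ | $O(\sqrt{nd})$ | no truthful mechanism improves the order |
| unit-demand, $d\ge n$ | $O(d)$ | $O(n)$ |

We have not optimized constants, and we do not prove a matching lower bound for Theorem 3.

### 1.3 Ideas and credit

It is known that demand can be estimated from bids to approach the optimal revenue [Se], even in a clock auction [LM]. Our exponents correspond to the sample complexities $\varepsilon^{-3}$ and $\varepsilon^{-3/2}$ of monopoly pricing [HMR, JTWZ], and Section 4 uses the two-distribution method of [HMR].

Such approximation results do not give Bulow–Klemperer theorems, because the supply is fixed. If values are almost constant, no number of extra bidders compensates for one wasted unit. Our ascending auction is designed so that a sample-path inequality controls the loss from withholding units.

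For different items we use the duality bound of [CDW], with thresholds from ghost bidders as in [CS]. Entry fees come from [Ya], their estimation from one bidder from [GK], and supply-limited VCG from [RTY]. For additive bidders, the new step is to resell declined items to a separate group. This removes the loss that entry fees otherwise cause.

## 2. Preliminaries

Write a value as $P(U)$, where the *quantile* $U$ is uniform on $(0,1)$ and $P\ge0$ is nonincreasing. The distribution is *regular* if $R(q)=qP(q)$ is concave. We extend $R$ continuously to $[0,1]$. An atom at the top is allowed, and so is $R(0)>0$. The virtual value is $\varphi=R'(U)\le P(U)$.

A regular distribution is *$\lambda$-regular* if $R'-(1-\lambda)P$ is nonincreasing. When there is a density, this says that $\lambda v-(1-F(v))/f(v)$ is nondecreasing.

Let $R^*=R(q^*)$ be the maximum of $R$, and $r^*=P(q^*)$. For identical units we assume $R^*>0$, the other case being trivial. In Sections 2–4, $c$ and $C$ are positive constants that depend only on $\lambda$ and may change from line to line.

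**Lemma 1 ([CDW]).** Consider one additive bidder with independent regular values $v_j=P_j(U_j)$. Let $(x,p)$ be an incentive compatible, individually rational allocation and payment rule. Fix $\gamma\in\mathbb R^d$, and call the item maximizing $v_j-\gamma_j$ the *favorite*, breaking ties by index. Put $\Phi_j=R_j'(U_j)$ for the favorite and $\Phi_j=v_j$ otherwise. Then
$$\mathbb E\,p\le\sum_jR_j(0)+\mathbb E\sum_jx_j\Phi_j .$$

*Proof.* The utility $u=x\cdot v-p\ge0$ is convex with subgradient $x\in[0,1]^d$. Fix $j$ and the other values, and view $u$ as a function of $q=U_j$. Item $j$ is the favorite on an interval $(0,t)$. Almost everywhere on it,
$$p-\sum_lx_l\Phi_l=-qP_j'(q)x_j-u=-(qu)'.$$
The integral over $(\delta,t)$ is at most $\delta u(\delta)\le R_j(\delta)+\delta u(t)$, which tends to $R_j(0)$ as $\delta\to0$. Average over the other values and sum over $j$. ∎

For identical units and $N$ bidders, the case $d=1$ is Myerson's bound
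$$\text{expected revenue}\le NR(0)+\mathbb E\sum_ix_i\varphi_i. \tag{1}$$
Let $U_{l:n}$ be the $l$-th smallest of $n$ uniform variables, with $U_{n:n-1}=1$. We use the standard formulas [My, BFL]
$$\mathrm{OPT}_{m,n}=nR(0)+\mathbb E\sum_{l\le m}R'(U_{l:n})_+=n\,\mathbb E\,R(\min\{U_{m:n-1},q^*\}). \tag{2}$$
If $q^*>0$, this is the revenue of VCG with reserve $r^*$. Without a reserve, $\mathrm{VCG}_{m,N}=N\,\mathbb E R(U_{m:N-1})$ for $N>m$.

**Lemma 2.** If $\lambda<1$, then $q^*\ge q_\lambda$, and for $q^*<q\le1$,
$$c(q-q^*)^2\le1-\frac{R(q)}{R^*}\le C\,\frac{(q-q^*)(q-q_\lambda)}{1-q^*}.$$

*Proof.* For $q>q^*$, $\lambda$-regularity gives
$$R'(q)\le(1-\lambda)(P(q)-r^*)\le(1-\lambda)R^*(1/q-1/q^*)\le-(1-\lambda)R^*(q-q^*).$$
Integrating gives the left inequality.

Let $w(q)=(q^{-\lambda}-1)/\lambda$, read as $-\ln q$ if $\lambda=0$. The slope $dP/dw=-q^{1+\lambda}P'$ has differential $-q^\lambda\,d(R'-(1-\lambda)P)\ge0$. As $w$ decreases in $q$, $P$ is a nonnegative concave function of $w\in[0,\infty)$. Hence $P/w$ is nondecreasing in $q$.

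Thus $R/R_\lambda$ is nondecreasing, where $R_\lambda(q)=qw(q)$. The function $R_\lambda$ increases strictly up to its maximizer $q_\lambda$, so $q^*\ge q_\lambda$. Also $R(q)/R^*\ge R_\lambda(q)/R_\lambda(q^*)$. The right inequality now follows from $|R_\lambda'(s)|\le C(s-q_\lambda)$ on $[q_\lambda,1]$ and $R_\lambda(q^*)\ge q_\lambda(1-q^*)$. ∎

## 3. Identical units: upper bounds

Since $k_\lambda(m,n)\le m$ by [BK], we may assume that $n$ is large. Throughout, $N=n+k\le2n$.

### 3.1 The trailing-stop auction

Fix an integer $M$ with $m<M<N$. Put $\theta=m/M$ and $\varepsilon=1-\theta$, and note that $\varepsilon\ge1/M$.

The auction raises the price until at most $m$ bidders remain. It then continues as long as one more exit cannot bring revenue down to $\theta$ times the best product of price and demand seen since $M$ bidders remained.

Formally, sort the bids as $V_1\ge\dots\ge V_N$, breaking ties by a fixed priority. Let $J$ be the largest $j\in\{1,\dots,m\}$ with
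$$(j-1)V_{j+1}\le\theta\max_{j<l\le M}lV_l. \tag{3}$$
The index $j=1$ always qualifies. Sell to the top $J$ bidders at price $V_{J+1}$, for revenue $\mathrm{Rev}=JV_{J+1}$.

The decision to stop uses only the bids of bidders who have already left. So this is a clock auction, and it is truthful [MS].

**Lemma 3.** For every bid profile, $\mathrm{Rev}\ge\theta\,lV_l$ for all $J<l\le M$. In particular, $\mathrm{Rev}\ge mV_{M+1}$.

*Proof.* If $J=m$, use $\theta l\le m$. Otherwise (3) fails at $J+1$, so $JV_{J+2}>\theta lV_l$ for $J+2\le l\le M$. This proves the claim for these $l$. Taking $l=J+2$ also gives $J>\theta(J+2)$, which proves it for $l=J+1$. The last assertion follows from $l=M$. ∎

So stopping late is safe. We next bound the loss from stopping early. Let $U_1<\dots<U_N$ be the sorted quantiles.

**Lemma 4.** Let $\varepsilon\le1/64$, and let $a>0$ satisfy $a\ge q^*$. Condition on $U_{M+1}=u>a$, and put $\mu=Ma/u$. Suppose that either

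- (i) $\mu\ge\varepsilon^{-2}$, or
- (ii) $\lambda<1$, $a=q^*$ and $\mu\ge\varepsilon^{-3/2}$.

Then $\mathbb E[\mathrm{Rev}\mid u]\ge(1-C\varepsilon)P(a)\mu$.

*Proof.* All probabilities are conditional on $u$. The $M$ smallest quantiles form an i.i.d. uniform sample from $(0,u)$. Define
$$S(q)=\#\{l\le M:U_l\le q\},\qquad Y(q)=\frac{uS(q)}{Mq},\qquad\rho(q)=\frac{R(q)}{R(a)}.$$
As $q$ decreases from $u$, $Y(q)$ is a martingale with mean $1$ and variance $(u/q-1)/M$. Put $Q=U_{J+1}$ and $\Lambda=(1-\rho(Q))\mathbf 1\{Q>a\}\in[0,1]$.

*Step 1: reduction to $\mathbb E\Lambda\le C\varepsilon$.* If $Q\le a$, Lemma 3 with $l=S(a)$ gives $\mathrm{Rev}\ge\theta P(a)S(a)$.

The event $\{J=j\}$ depends only on $U_{j+1},\dots,U_M$. So, given the history $\mathcal H=(J,U_{J+1},\dots,U_M)$, the winners' quantiles form an i.i.d. uniform sample from $(0,Q)$. If $Q>a$, then $\mathbb E[S(a)\mid\mathcal H]=Ja/Q$, and therefore $\mathrm{Rev}=P(a)\rho(Q)\,\mathbb E[S(a)\mid\mathcal H]$. Combining the two cases,
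$$\mathbb E\,\mathrm{Rev}\ge P(a)\,\mathbb E[S(a)(1-\varepsilon-\Lambda)].$$
The variable $S(a)$ has mean $\mu$ and variance at most $\mu$. By Cauchy–Schwarz, $\mathbb E[S(a)\Lambda]\le\mu\,\mathbb E\Lambda+\sqrt{\mu\,\mathbb E\Lambda}$. Since $\varepsilon\mu\ge1$, it suffices to show $\mathbb E\Lambda\le C\varepsilon$.

*Step 2: blocks.* Let $a_i$ be the first point of $[a,u]$ at which $\rho\le1-i\varepsilon$, or $u$ if there is none. For each $i\ge0$ with $a_i<u$, *block $i$* is $[a_i,a_{i+1}]$. Every such index satisfies $i\le1/\varepsilon$.

Concavity gives $(i+1)(a_{i+1}-a_i)\le a_{i+1}-a$. Hence
$$\sigma_i^2:=\operatorname{Var}\big(Y(a_i)-Y(a_{i+1})\big)=\frac a\mu\cdot\frac{a_{i+1}-a_i}{a_ia_{i+1}}\le\frac1{\mu(i+1)}\cdot\frac{a_{i+1}-a}{a_{i+1}}.$$
In case (i) this is at most $\varepsilon^2/(i+1)$. In case (ii), Lemma 2 gives $a_{i+1}-a\le C\sqrt{(i+1)\varepsilon}$ and $a_{i+1}\ge q_\lambda$. In both cases $\varepsilon/\mu\le\varepsilon^{5/2}$, and so
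$$\sigma_i^2+\varepsilon/\mu\le C\varepsilon^2/\sqrt{i+1}.$$

Call block $i$ *bad* if $|Y(q)-Y(a_{i+1})|>\varepsilon/16$ for some $q$ in it. The increment $Y(a_i)-Y(a_{i+1})$ is a sum of $M$ independent centered variables, each at most $1/\mu$ in absolute value. Bernstein's inequality, combined with Doob's maximal inequality, gives
$$\Pr[\text{block }i\text{ is bad}]\le2\exp\Big(-\frac{c\varepsilon^2}{\sigma_i^2+\varepsilon/\mu}\Big)\le2e^{-c\sqrt{i+1}}.$$
Let $I$ be one plus the largest bad index, or $0$ if no block is bad. Then $\mathbb EI\le\sum_i2(i+1)e^{-c\sqrt{i+1}}\le C$.

Let $G$ be the event that $Y\ge1/2$ throughout $[a,u]$. Kolmogorov's inequality gives $\Pr[G^c]\le4/\mu\le\varepsilon/2$.

*Step 3: on $G$ we have $\Lambda\le I\varepsilon$.* Otherwise $Q$ lies in a block of index at least $I$. By (3), there is $q'\in[Q,u]$ with $(S(Q)-2)P(Q)\le\theta S(q')P(q')$. Since $S(Q)\ge\mu/2\ge4/\varepsilon$, this implies
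$$(1-\varepsilon/2)\,Y(Q)\rho(Q)\le(1-\varepsilon)\,Y(q')\rho(q'). \tag{4}$$
Put $D=\rho(Q)-\rho(q')\in[0,1]$. The interval $[Q,q']$ is covered by at most $2+D/\varepsilon$ blocks, none of them bad. On each, $Y$ varies by at most $\varepsilon/8$. As $Y(Q)\ge1/2$ and $\rho(Q)\le1$,
$$Y(q')\le Y(Q)(1+\varepsilon/2+D/4),\qquad\rho(q')\le\rho(Q)(1-D).$$
So $Y(q')\rho(q')\le(1+\varepsilon/2)Y(Q)\rho(Q)$. This contradicts (4), because $\rho(Q)>0$ and $(1-\varepsilon)(1+\varepsilon/2)<1-\varepsilon/2$.

Thus $\mathbb E\Lambda\le\varepsilon\,\mathbb EI+\Pr[G^c]\le C\varepsilon$. ∎

### 3.2 The extra bidders pay for the loss

Suppose $q^*>0$. Let $S^*$ count the quantiles, among all $N$, that are at most $q^*$. Define
$$\mathcal E=\{U_{M+1}>q^*\}=\{S^*\le M\},\qquad W=r^*\,\mathbb E[S^*;\mathcal E]=r^*\,\mathbb E\Big[\frac{Mq^*}{U_{M+1}};\mathcal E\Big].$$
The revenue of VCG with reserve $r^*$ and $M$ units is
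$$\mathrm{OPT}_{M,N}=M\,\mathbb E[V_{M+1};\mathcal E^c]+W. \tag{5}$$
The quantity $W$ may be exponentially small. We will bound both the loss and the gain by multiples of it.

**Lemma 5.** If $\theta\ge n/N$, then $\mathrm{OPT}_{m,n}\le\theta\,\mathrm{OPT}_{M,N}-(\theta-n/N)W$.

*Proof.* Choose $n$ of the $N$ bidders at random. Let $y_l$ be the probability that the bidder of rank $l$ is among the top $m$ chosen bidders. Then $y_l\le n/N\le\theta$ and $\sum_ly_l=\theta M$. With $\psi_l=R'(U_l)_+$, formula (2) gives
$$\mathrm{OPT}_{m,n}=nR(0)+\mathbb E\sum_ly_l\psi_l.$$
Since $\psi_l$ is nonincreasing in $l$, we always have $\sum_ly_l\psi_l\le\theta\sum_{l\le M}\psi_l$. On $\mathcal E$ we have $\psi_l=0$ for $l>M$, so there $\theta$ can be replaced by $n/N$. Hence
$$\theta\,\mathrm{OPT}_{M,N}-\mathrm{OPT}_{m,n}\ge(\theta-n/N)\Big(NR(0)+\mathbb E\Big[\sum_l\psi_l;\mathcal E\Big]\Big).$$
Finally, $\mathbb E[\sum_l\psi_l\mid S^*]=S^*(r^*-R(0)/q^*)$ and $\mathbb ES^*=Nq^*$. So the last factor is at least $W$. ∎

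**The case $\lambda<1$ and $m\ge q_\lambda n$.** Take $M=\lceil m(1+2q_\lambda^{-4/3}n^{-2/3})\rceil$. Then $\varepsilon=\Theta(n^{-2/3})$, and $Mq^*/u\ge q_\lambda^2n\ge\varepsilon^{-3/2}$ for all $u\le1$.

Apply Lemma 4(ii) on $\mathcal E$ and Lemma 3 on $\mathcal E^c$. By (5),
$$\mathbb E\,\mathrm{Rev}\ge\theta\,\mathrm{OPT}_{M,N}-C\varepsilon W. \tag{6}$$
Take $k=\lceil C'\varepsilon n\rceil$ with $C'$ a large constant. Then $M<N$ and $\theta-n/N=k/N-\varepsilon\ge C\varepsilon$. Lemma 5 gives $\mathbb E\,\mathrm{Rev}\ge\mathrm{OPT}_{m,n}$. Thus $k=O(n^{1/3})$ suffices.

**The case $\lambda=1$.** If $m<4n^{2/3}$, use [BK]. Otherwise take $M=\lceil m(1+4n^{-1/3})\rceil$, so that $2n^{-1/3}\le\varepsilon\le5n^{-1/3}$. Again take $k=\lceil C'\varepsilon n\rceil$. Put $t=2M/N$ and $u=U_{M+1}$. If $t<1$, Chebyshev's inequality gives $\Pr[\mathrm{Bin}(N,t)\le M]\le2/M$.

First suppose $q^*\ge n^{-1/3}$. If $q^*+t<1$, then given $S^*$, the number of quantiles below $q^*+t$ stochastically dominates $\mathrm{Bin}(N,t)$. So in all cases
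$$\Pr[u>q^*+t]\le(2/M)\Pr[\mathcal E].$$
Since $Mq^*/u$ decreases in $u$, this event contributes at most $2W/M\le2\varepsilon W$ to $W$. On the rest of $\mathcal E$,
$$Mq^*/u\ge\tfrac13\min\{M,Nq^*\}\ge\varepsilon^{-2}.$$
So Lemma 4(i) with $a=q^*$ gives (6), and we finish as before.

Now suppose $q^*<a:=n^{-1/3}$. Concavity gives $R(a)\ge(1-a)R^*$. Since $Na\le M/2$, Chebyshev's inequality shows that $H=\{a<u\le t\}$ has probability at least $1-4/M$. On $H$ we have $Ma/u\ge Na/2\ge\varepsilon^{-2}$. Lemma 4(i) and Cauchy–Schwarz give
$$\mathbb E\,\mathrm{Rev}\ge(1-C\varepsilon)MR(a)\,\mathbb E[1/u;H]\ge(1-C\varepsilon)MR(a)\frac{\Pr[H]^2}{\mathbb Eu}.$$
As $\mathbb Eu=(M+1)/(N+1)$, this is at least $(1-C\varepsilon)NR^*$. For large $C'$ it exceeds $nR^*\ge\mathrm{OPT}_{m,n}$. Thus $k=O(n^{2/3})$ suffices.

### 3.3 VCG near and below the threshold $q_\lambda$

Let $\lambda<1$ and $\xi=(m/n-q_\lambda)_+\le n^{-1/3}$. We show that VCG needs only $O(1+n\xi^2)$ extra bidders. If $q^*=1$, one suffices, so assume $q^*<1$. Put $U=U_{m:N-1}$.

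In (2), a new bidder adds her whole positive virtual value whenever fewer than $m$ earlier bidders have quantile below $q^*$. Hence
$$\mathrm{OPT}_{m,N}-\mathrm{OPT}_{m,n}\ge kR^*\Pr[U>q^*].$$
Let $\mathbb E'$ denote expectation given $U>q^*$. Put $y=(U-q^*)/(1-q^*)$ and $Z=\mathbb E'[y(U-q_\lambda)]$. By Lemma 2,
$$\mathrm{OPT}_{m,N}-\mathrm{VCG}_{m,N}\le CNZ\,R^*\Pr[U>q^*].$$
So it suffices to have $k\ge CNZ$.

The density of $U$ is proportional to $q^{m-1}(1-q)^{N-m-1}$. Integrating the derivative of $(q-q^*)q^m(1-q)^{N-m}$ over $[q^*,1]$ gives
$$\mathbb E'[(U-q^*)(NU-m)]=\mathbb E'[U(1-U)]\le1-q^*.$$
As $m/N\le q_\lambda+\xi$, we get $Z\le1/N+\xi\,\mathbb E'y$. Also $y\le(U-q_\lambda)/(1-q_\lambda)$, so $(\mathbb E'y)^2\le Z/(1-q_\lambda)$. Together these give
$$Z\le2/N+\xi^2/(1-q_\lambda).$$
Hence $k=O(1+n\xi^2)$ suffices. This completes the upper bounds in Theorem 1.

## 4. Identical units: lower bounds

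Fix a mechanism with $N=n+k\le2n$ bidders that earns at least $\mathrm{OPT}_{m,n}$ throughout the class. We use only (1) and the fact that its allocation rule does not depend on the prior. So the bounds also hold for BIC mechanisms in which only the payments depend on the prior.

We specify a distribution on $[0,\infty)$ by its virtual value function $\varphi(v)<v$. Its hazard rate is then $h(v)=1/(v-\varphi(v))$. For two such distributions,
$$\mathrm{KL}(F_0\|F_1)=\int(1-F_0)\Big(h_0\ln\frac{h_0}{h_1}-h_0+h_1\Big)\le\int(1-F_0)\frac{(h_1-h_0)^2}{h_1}. \tag{7}$$

### 4.1 The case $\lambda<1$

Let $\alpha=1-\lambda$, $r=1/\alpha$ and $0<b\le1/6$. Define two $\lambda$-regular distributions by
$$\varphi_0(v)=\alpha(v-r)+3\alpha b\,\mathbf 1\{v\ge r-b\},\qquad\varphi_1(v)=\alpha(v-r)+3\alpha b\,\mathbf 1\{v\ge r-2b\}.$$
These functions differ only on $I=[r-2b,r-b)$, where $\varphi_0\le-\alpha b$ and $\varphi_1\ge\alpha b$. On $I$, both densities lie between positive constants and the hazard rates differ by $O(b)$. By (7), $\mathrm{KL}(F_0\|F_1)\le Cb^3$.

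If $k=0$, the mechanism must maximize virtual surplus almost surely under both priors. When all values lie in $I$, it must then sell nothing and also sell $m$ units. Hence $k\ge1$. The same follows for the larger class of regular distributions.

Now suppose $\xi=m/n-q_\lambda>0$, and take $b=c'\min\{n^{-1/3},\xi\}$ for a small constant $c'\le1/6$. By Pinsker's inequality, $F_0^{N-1}$ and $F_1^{N-1}$ are within total variation distance $1/2$. So for each bidder $i$,
$$\mathbb E_0[x_i;\,v_i\in I]+\mathbb E_1[1-x_i;\,v_i\in I]\ge\frac12\int_I\min\{f_0,f_1\}\ge cb.$$
The right side of (1) equals $NR^*-\mathbb E\sum_i((\varphi_i)_+-x_i\varphi_i)$. Therefore, under one of the two priors, the revenue is at most $NR^*-cnb^2$.

We next bound $\mathrm{OPT}$ from below. Without the jump in $\varphi$, the distribution has density at most $1$, and $r$ has quantile $q_\lambda$. So both priors satisfy $q_\lambda\le q^*\le q_\lambda+2b\le m/n-b$. On $[q_\lambda/2,q^*]$ we have $R'(q)\le C(b+q^*-q)$. It follows that
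$$R^*-R(q)\le C(b+q^*-q)^2\le C(m/n-q)^2\qquad(q\le q^*),$$
where the range $q<q_\lambda/2$ is covered by $R^*\le r$.

The variable $U_{m:n-1}$ has mean $m/n$ and variance at most $1/n$. So (2) gives $\mathrm{OPT}_{m,n}\ge nR^*-C$ under both priors. Hence $kr\ge cnb^2-C$. Together with $k\ge1$, this proves Theorem 1(b). ∎

### 4.2 The case $\lambda=1$

We prove that for every integer $1\le s\le m$,
$$k\ge s-\tfrac7{12}-600\,\delta s,\qquad\text{where }\delta=(s^3/n^2)^{1/4}. \tag{8}$$
We may assume $\delta\le1/600$ and $k\le s$. Put $b=1/\delta$ and $H=n/(4s)-1$. Then $H\ge n/(8s)$ and $1\le b\le H/2$.

Let $\varphi_0\equiv-1$, and let $\varphi_1$ equal $-1$ below $H$ and $b$ from $H$ on. Then $R_0(q)=1-q$ and $R_1(0)=(H-b)/(H+1)\le1$. Under both priors, a value is at least $H$ with probability $4s/n$. By (7),
$$\mathrm{KL}(F_0\|F_1)\le\int_H^\infty\frac{(b+1)^2}{(v+1)^3(v-b)}\,dv\le\frac{8b^2}{3H^3}.$$
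By Pinsker's inequality, $F_0^N$ and $F_1^N$ are within total variation distance $37\delta$.

Let $X=\sum_ix_i\mathbf 1\{v_i\ge H\}$. From $(z-a)_+\le z^2/(4a)$ we get
$$\mathbb E\big(s-\mathrm{Bin}(n,4s/n)\big)_+\le\tfrac13,\qquad\mathbb E\big(\mathrm{Bin}(N,4s/n)-16s\big)_+\le\tfrac14.$$
Applying (1) and (2) under each prior gives
$$n\le N-\mathbb E_0X,\qquad nR_1(0)+b(s-\tfrac13)\le NR_1(0)+b\,\mathbb E_1X.$$
The same inequalities follow from bounded distributions, by truncating both priors at a level that tends to infinity.

Comparing the expectations of $\min\{X,16s\}$ under the two priors now yields
$$s-\tfrac13-k\delta\le\mathbb E_1X\le\mathbb E_0X+16s\cdot37\delta+\tfrac14\le k+592\,\delta s+\tfrac14.$$
This proves (8).

Taking $s=\min\{m,\lfloor cn^{2/3}\rfloor\}$, and using $k\ge1$ for small $n$, gives $k=\Omega(\min\{m,n^{2/3}\})$. Taking $s=m$ and using that $k$ is an integer gives the other two assertions of Theorem 1(a). ∎

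## 5. Additive bidders

We begin with a single-item lemma that is also used in Section 6.

**Lemma 6.** Fix a regular distribution and an integer $K\ge10n$. Put $c=P(1/K)$ and $g=\max_q(R(q)-cq)$. Let $V$ be the highest of $n$ values. Let $\beta$ and $\beta'$ each be the second highest of at least $6K$ independent values. Then $\min\{c,\beta,\beta'\}$ stochastically dominates $\min\{c,V\}$, and
$$\mathbb E(\min\{\beta,\beta'\}-c)_+\ge Kg/2.$$

*Proof.* We may assume that both groups have size $N=6K$. Write $\min\{\beta,\beta'\}=P(Q)$, where $Q$ is the larger of the two quantiles. Then
$$\Pr[Q>q]\le2(1+Nq)(1-q)^{N-1}.$$
For $q\ge1/K$ this is at most $2(1+Nq)e^{-Nq/2}(1-q)^n\le(1-q)^n$. This proves the first claim.

For $q=1/(2K)$ the bound is at most $8e^{-2.95}<1/2$. The function $R(q)-cq$ is concave and nonnegative on $[0,1/K]$, and it attains $g$ there. Its value at the midpoint is therefore at least $g/2$. So $P(1/(2K))-c\ge Kg$, which proves the second claim. ∎

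For any $c\ge0$, the quantity $g=\max_q(R(q)-cq)$ satisfies
$$g=R(0)+\mathbb E(\varphi-c)_+,\qquad\Pr[v\ge c+z]\le g/z\quad(z>0). \tag{9}$$

### 5.1 Entry fees with resale

Let $K=10n$ and $N=6K$. Split the $2N+1$ bidders into a bidder $0$ and two groups $A$ and $B$ of size $N$.

1. For $i\in A$, let $\pi_{ij}$ be the highest bid on item $j$ in $A\setminus\{i\}$. Define her surplus $s_i=\sum_j(v_{ij}-\pi_{ij})_+$ and her entry fee $e_i=\sum_j(v_{0j}-\pi_{ij})_+$.
2. If $s_i\ge e_i$, she pays $e_i$ and buys, at price $\pi_{ij}$, each item $j$ on which she is the highest bidder in $A$. Ties follow a fixed priority.
3. Each unsold item is sold to $B$ by a second-price auction.

Bidder $0$ receives nothing and pays nothing. Each bidder in $A$ gets her best option from a menu that she cannot influence. The bidders in $B$ cannot influence which items reach them. So the mechanism is truthful.

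**The benchmark.** Let $\gamma_j$ be the highest of $N-1$ fresh values for item $j$. For another fresh bidder $v$, put
$$w_j=(v_j-\gamma_j)_+,\qquad\Gamma=\mathbb E\Big[\sum_jw_j-\max_jw_j\Big].$$
Let $c_j,g_j,V_j$ be as in Lemma 6, with $V_j$ the highest value among the $n$ original bidders.

Condition on $\gamma$, and apply Lemma 1 to each bidder's interim rule in any BIC mechanism. For a nonfavorite item, write $\Phi_{ij}=\min\{v_{ij},\gamma_j\}+(v_{ij}-\gamma_j)_+$. The second terms contribute at most $n\Gamma$ in expectation.

What remains of $\Phi_{ij}$ is either $\varphi_{ij}$ or $\min\{v_{ij},\gamma_j\}$, and both are at most $V_j$. Since $\sum_ix_{ij}\le1$, the remaining contribution of item $j$ is at most
$$\min\{c_j,V_j\}+\sum_i(\varphi_{ij}-c_j)_++(\min\{V_j,\gamma_j\}-c_j)_+.$$
By (9), the expectation of the middle term plus $nR_j(0)$ equals $ng_j$. The expectation of the last term is at most
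$$\int_0^\infty n\min\{1/K,\,g_j/z\}\,\min\{1,\,Ng_j/z\}\,dz=(2+\ln6)\,ng_j\le4ng_j.$$
Therefore
$$\mathrm{OPT}\le\sum_j\big(\mathbb E\min\{c_j,V_j\}+5ng_j\big)+n\Gamma. \tag{10}$$

**Item payments cover the sum.** Let $\beta_j$ and $\beta_j'$ be the second-highest values for $j$ in $A$ and in $B$. Given the bids outside $B$, the expected payment for $j$ is either $\beta_j$ or $\mathbb E\beta_j'$. By Jensen's inequality and Lemma 6, its overall expectation is at least
$$\mathbb E\min\{\beta_j,\beta_j'\}\ge\mathbb E\min\{c_j,V_j\}+5ng_j.$$

**Entry fees cover $n\Gamma$.** Fix $i\in A$ and condition on $\pi_i$, which has the same law as $\gamma$. Then $s_i$ and $e_i$ are i.i.d., so her expected fee is at least $\frac12\mathbb E\min\{s_i,e_i\}$.

Let $L$ be a uniformly random set of items. Keep only the terms of $s_i$ in $L$ and the terms of $e_i$ outside $L$. Since the items are independent,
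$$\mathbb E\min\{s_i,e_i\}\ge\mathbb E\min\Big\{\sum_{j\in L}w_j,\ \sum_{j\notin L}w_j\Big\}.$$
Sort $w_{(1)}\ge w_{(2)}\ge\cdots$ and pair consecutive items. The set $L$ splits the $t$-th pair with probability $1/2$, in which case that pair adds at least $w_{(2t)}$ to both sums. Also $\sum_tw_{(2t)}\ge\frac12\sum_{l\ge2}w_{(l)}$. So the right side is at least $\Gamma/4$.

The total expected fee is thus at least $N\Gamma/8\ge n\Gamma$. By (10), the mechanism earns at least $\mathrm{OPT}$. Together with the $O(\sqrt{nd})$ bound for VCG [BW], this proves the upper bound in Theorem 2.

### 5.2 The lower bound

Let $E_T$ be the distribution on $[1,T]$ with $\Pr[v\ge z]=1/z$. Its virtual value is $T$ at the atom $T$ and $0$ below it. We use the following result.

**Theorem ([DRWX, Section 3]).** There are absolute constants $\kappa>1$ and $\eta>0$ such that the following holds when $d\ge2$ and $n/d$ is sufficiently large. If $T=\kappa\sqrt{nd}$ and all $d$ items have distribution $E_T$, then
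$$\mathrm{OPT}\ge dT\big(1-(1-1/T)^{n+\eta\sqrt{nd}}\big).$$

Take any truthful mechanism for this prior, with $N=n+k\le2n$ bidders. Let $O_i$ be the set of items that no bidder other than $i$ values at $T$.

Since truth-telling is dominant, we may apply Lemma 1 to bidder $i$ separately for each profile of the other bids. Use $\gamma_j=0$ for $j\in O_i$ and $\gamma_j=T$ otherwise. The revenue is then at most $\sum_j\mathbb E\max_i\Phi_{ij}$, and always $0\le\Phi_{ij}\le T$.

Condition on the event that nobody values item $j$ at $T$. Then $j\in O_i$ for every $i$. So $\Phi_{ij}\ge z>0$ requires both $v_{ij}\ge z$ and $v_{il}\ge z$ for some other item $l\in O_i$. By independence and a union bound,
$$\Pr\big[\max_i\Phi_{ij}\ge z\big]\le Nd\,e^{-(n-1)/T}/z^2.$$
Since $\int_0^\infty\min\{1,A/z^2\}\,dz=2\sqrt A$, the conditional expectation of $\max_i\Phi_{ij}$ is at most $\zeta T$, where $\zeta=3e^{-(n-1)/(2T)}$. The revenue is therefore at most
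$$dT\big(1-(1-\zeta)(1-1/T)^{N}\big).$$
To reach $\mathrm{OPT}$ we need $(1-\zeta)(1-1/T)^k\le e^{-\eta/\kappa}$.

For a small absolute constant $\eta'>0$ and $2\le d\le\eta'n$, we have $1-\zeta\ge e^{-\eta/(2\kappa)}$. Then $1-k/T\le e^{-\eta/(2\kappa)}$, so $k=\Omega(\sqrt{nd})$.

If $d>\eta'n$, use $\lfloor\eta'n\rfloor$ such items and give the others value zero. This yields $k=\Omega(n)$ for large $n$. For bounded $n$, Section 4.1 with $m=1$ shows that a prior-independent mechanism needs $k\ge1$. This proves Theorem 2. ∎

## 6. Unit-demand bidders

Let $K=110n$ and $N=22K$. Run VCG over matchings of size at most $K$. Break ties by a fixed infinitesimal perturbation of the edge weights, so that optimal matchings are unique.

**Thresholds for the analysis.** Let $\tau\ge0$ be least with $\sum_j\min\{1/K,\Pr[v_j>\tau]\}\le1$. Choose numbers $t_j$ with
$$\min\{1/K,\Pr[v_j>\tau]\}\le t_j\le\min\{1/K,\Pr[v_j\ge\tau]\}$$
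and $\sum_jt_j\le1$, with equality if $\tau>0$.

Call item $j$ *scarce* if $t_j=1/K$. There are at most $K$ scarce items. Put $c_j=P_j(1/K)\ge\tau$ for scarce items and $c_j=\tau$ for the others. In both cases $\Pr[v_j>c_j]\le t_j$. Define $g_j$ from $c_j$ as in (9).

If $j$ is not scarce, then $g_j\le2\tau t_j$. To see this, put $q=\Pr[v_j>\tau]\le t_j$. If $q=0$, then $g_j=0$. Otherwise concavity gives
$$g_j\le\max_{[0,q]}R_j\le\frac{R_j(q)}{1-q}=\frac{q\tau}{1-q}\le2\tau t_j.$$

**The benchmark.** We may assume that a BIC mechanism gives each bidder at most one item. Keeping only her best reported item preserves her truthful utility and does not help a misreport. Lemma 1 then applies, and we take $\gamma_j=c_j$.

With $w_j=(v_j-c_j)_+$, (9) gives
$$\mathbb E\sum_{j\text{ nonfavorite}}w_j\le\sum_j\mathbb E\Big[w_j\sum_{l\ne j}\frac{g_l}{w_j};\,w_j>0\Big]\le\sum_lg_l.$$
Now use $\Phi_{ij}\le\tau+(\min\{c_j,V_j\}-\tau)_++(\Phi_{ij}-c_j)_+$. At most $n$ items are allocated, so the first terms contribute at most $n\tau$. The last terms, together with $n\sum_jR_j(0)$, contribute at most $2n\sum_jg_j$. The items that are not scarce account for at most $4n\tau$ of this. Hence
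$$\mathrm{OPT}\le5n\tau+\sum_{j\text{ scarce}}\Big(\mathbb E(\min\{c_j,V_j\}-\tau)_++2ng_j\Big). \tag{11}$$

**The revenue.** Let $z_j$ be the highest value for $j$ among the unmatched bidders. The winner of $j$ pays at least $z_j$, and at least $z_l$ for every unsold item $l$, because an unmatched bidder could replace her. If fewer than $K$ items are sold, then $z_l=0$ for every unsold $l$.

So the revenue is at least the sum of $z_j$ over any set of at most $K$ items. With $Z=\#\{j:z_j\ge\tau\}$, this gives
$$\mathrm{Rev}\ge\tau\min\{K,Z\}+\sum_{j\text{ scarce}}(z_j-\tau)_+. \tag{12}$$

*The scarce items.* Adding item $j$ to the market without $j$ creates at most one new winner; a similar stability property is used in [RTY]. To prove it, view matchings as circulations through a source, the bidders, the items and a sink, with a return arc of capacity $K$. Decompose the difference of the two optima into sign-consistent simple cycles.

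A cycle that avoids $j$ could be added to the old optimum and also subtracted from the new one, contradicting their unique optimality. So there is at most one cycle, and it leaves the source at most once.

Hence $z_j$ is at least the second-highest value for $j$ among the bidders who are unmatched in the market without $j$. That set has at least $21K$ members and is independent of the values for $j$. By Lemma 6, for scarce $j$,
$$\mathbb E(z_j-\tau)_+\ge\mathbb E(\min\{c_j,V_j\}-\tau)_++2ng_j.$$

*The term $5n\tau$.* Assume $\tau>0$. Join bidder $i$ to item $j$ if her quantile for $j$ is below $t_j$, which implies $v_{ij}\ge\tau$. Split the bidders into $22$ groups of size $K$. Call an edge *isolated* if it shares no endpoint with another edge of its group.

The pair $(i,j)$ is an isolated edge with probability
$$t_j(1-t_j)^{K-1}\prod_{l\ne j}(1-t_l)\ge\frac{t_j}{4e}\ge\frac{t_j}{11}.$$
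So the expected number of isolated edges is at least $N/11=2K$. At most $K$ of them touch winners. Each group has at most $\min\{K,Z\}$ isolated edges that touch unmatched bidders. Therefore $\mathbb E\min\{K,Z\}\ge K/22=5n$.

Comparing (11) with (12) proves Theorem 3. ∎
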